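\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TP}{\Gamma_{\mathrm{TP}}}
\newcommand{\BR}{\Gamma^{\mathrm{br}}_{\mathrm{TP}}}

\title[Branching in the two-phase $p$-Bernoulli problem]{Optimal regularity and the branching set in the two-phase Bernoulli problem for the $p$-Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free boundaries of a minimizer of the two-phase Bernoulli functional for the $p$-Laplacian are $C^{1,1/2}$ near every two-phase point, and that the branching set is $(n-2)$-rectifiable with locally finite Minkowski content. Both results hold for all $n\ge2$ and $1<p<\infty$, and both are optimal. The main step is a strong unique continuation theorem at branching points.
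\end{abstract}
\maketitle

\section{Introduction and main results}

Let $D\subset\bR^n$ be open, $n\ge2$, $1<p<\infty$ and $\lambda_\pm>0$. We consider the functional
\[
J_{\mathrm{TP}}(v,D)=\int_D|\nabla v|^p+(p-1)\lambda_+^p\chi_{\{v>0\}}+(p-1)\lambda_-^p\chi_{\{v<0\}}\,dx ,
\]
which for $p=2$ goes back to Alt, Caffarelli and Friedman \cite{ACF}. We use the following terminology.
\begin{itemize}
\item A \emph{minimizer} is a function $u$ that minimizes $J_{\mathrm{TP}}$, for its own boundary values, in every ball compactly contained in $D$.
\item Its phases are $\Omega_u^\pm=\{\pm u>0\}$, and $u^\pm=\max\{\pm u,0\}$.
\item The set of \emph{two-phase points} is $\TP=\partial\Omega_u^+\cap\partial\Omega_u^-\cap D$.
\item The \emph{branching set} $\BR$ consists of the points $x_0\in\TP$ such that $|B_r(x_0)\cap\{u=0\}|>0$ for all $r>0$. It is closed in $D$.
\end{itemize}
The Euler--Lagrange system is
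\begin{equation}\label{EL}
\begin{cases}
\Delta_pu=0&\text{in }\Omega_u^+\cup\Omega_u^-,\\
|\nabla u^+|^p-\lambda_+^p=|\nabla u^-|^p-\lambda_-^p\ge0&\text{on }\TP,\\
|\nabla u^\pm|=\lambda_\pm&\text{on }(\partial\Omega_u^\pm\cap D)\setminus\TP .
\end{cases}
\end{equation}

For $p=2$, De Philippis, Spolaor and Velichkov \cite{DSV} showed that $\partial\Omega_u^\pm$ are $C^{1,\eta}$ near $\TP$. For general $p$, Bayrami and Fotouhi \cite{BF} obtained $C^{1,\eta}$ regularity for every $\eta<1/3$ at points where $u$ is close to a two-plane solution. After the partial result \cite{BF2}, Bayrami \cite{Ba} removed this flatness hypothesis, with the same range of exponents. Our first theorem gives the optimal exponent.

\begin{theorem}[Optimal regularity]\label{T1}
Let $u$ be a minimizer and $x_0\in\TP$. In a neighborhood of $x_0$, the boundaries $\partial\Omega_u^\pm$ are $C^{1,1/2}$ graphs, and $u^\pm$ is $C^{1,1/2}$ on $\overline{\Omega_u^\pm}$.
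\end{theorem}

Two such graphs could still touch along an arbitrary closed set. The second theorem shows that this does not happen.

\begin{theorem}[The branching set]\label{T2}
Let $u$ be a minimizer. Then $\BR$ is countably $(n-2)$-rectifiable. For each compact $K\subset D$ there is $C=C(u,K)$ such that
\[
|\{x:\dist(x,\BR\cap K)<\rho\}|\le C\rho^2\qquad(0<\rho<1).
\]
In particular $\mathcal H^{n-2}(\BR\cap K)<\infty$, and for $n=2$ the branching points are isolated.
\end{theorem}

The main difficulty in Theorem \ref{T2} is to exclude branching of infinite order.

\begin{theorem}[Unique continuation]\label{T3}
Let $0\in\BR$, and write $\partial\Omega_u^\pm=\{x_n=f_\pm(x')\}$ near $0$, with $f_-\le f_+$. There is $N<\infty$ such that, for all small $r$,
\[
\sup_{|x'|<r}\Big(f_+(x')-f_-(x')+|\nabla u^+|^p(x',f_+(x'))-\lambda_+^p\Big)\ge r^N .
\]
\end{theorem}

\begin{proposition}[Sharpness]\label{P:sharp}
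For all $n\ge2$ and $1<p<\infty$, with $\lambda_+=\lambda_-$, there is a minimizer in a ball whose branching set is a piece of an $(n-2)$-plane and whose free boundaries are not $C^{1,\gamma}$ for any $\gamma>1/2$.
\end{proposition}

We use the preprint \cite{Ba} only to dispense with flatness. At flat two-phase points our results rest on \cite{BF} instead. We do not address singularities of the one-phase part of the free boundary.

The closest earlier results concern the Laplacian. Ferreri and Velichkov \cite{FV} proved $C^{1,1/2}$ regularity for a one-sided two-phase problem. Branching in the plane is analyzed in \cite{DSV2,FSV1,FSV3}, and the boundary branching set of the one-phase problem in \cite{FSV2}. The recent preprint \cite{X} also concerns the branching set. Its full text was not available to us. It appears to treat $p=2$, and we claim no priority in that case. We know of no earlier bound on the branching set for $p\ne2$.

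As in \cite{FV,FSV1}, a hodograph transform leads to a nonlinear thin two-membrane problem. Its solutions with neither gap nor excess gradient form an infinite-dimensional family, so finite vanishing order of the solution itself says nothing about the gap. We use instead that the gap and the excess gradient are both \emph{nonnegative}. Testing the boundary condition with a suitable homogeneous distribution controls high negative moments of both, because they enter with the same sign. For homogeneous solutions of the Signorini problem, the same sign underlies the frequency gaps of Franceschini and Savin \cite{FrS}. Once the order is finite, we construct a monotone frequency and follow the scheme of Naber and Valtorta \cite{NV}, as adapted in \cite{DMSV,FS}.

\section{Basic properties of minimizers}

We write $\Sigma=\{x_n=0\}$, $B_r'=B_r\cap\Sigma$, $B_r^\pm=B_r\cap\{\pm x_n>0\}$ and $\bar x=(x',-x_n)$. The ball of $\mathbb C^n$ is $\cB_r$. For a function $w=(w_+,w_-)$ on $B_r^+\cup B_r^-$, H\"older norms are taken separately on the two closed half-balls, $\nabla w$ is the pointwise gradient, and $[w]=w_+-w_-$ on $\Sigma$. We put $w_r(z)=w(rz)/r$.

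\begin{theorem}[{\cite[Theorem 1.1]{BF} at flat points, \cite[Theorem 1.1]{Ba} in general}]\label{T:known}
Let $u$ be a minimizer and $0\in\TP$. After a rotation, $\Omega_u^+=\{x_n>f_+(x')\}$ and $\Omega_u^-=\{x_n<f_-(x')\}$ near $0$. Here $f_-\le f_+$ are $C^{1,\eta}$ for all $\eta<1/3$, and $\nabla f_\pm(0)=0$.
\end{theorem}

By \cite{Li}, $u^\pm$ is then $C^{1,\eta}$ up to $\partial\Omega_u^\pm$ for some $\eta\in(0,1/3)$, which we fix. The conditions \eqref{EL} hold pointwise; see \cite[Sections 3 and 5]{BF} or \cite[Lemma 2.3]{Ba}.

\subsection{The two-membrane problem}
Following \cite{KNS}, define $w_\pm$ near $0$ by $u(x',w_\pm(x',t))=\lambda_\pm t$ for $\pm t>0$. Let
\[
F(\xi)=\tfrac1p\big((1+|\xi'|^2)^{p/2}\xi_n^{1-p}+(p-1)\xi_n\big),\qquad a=\nabla F .
\]
The function $F$ is analytic, with positive definite Hessian, near $\{\xi'=0,\ \xi_n>0\}$. Moreover $a_n(\nabla w_\pm)=\frac{p-1}p(1-|\nabla u^\pm|^p/\lambda_\pm^p)$. Choose $\kappa_\pm$ proportional to $\lambda_\pm^p$ with $1/\kappa_++1/\kappa_-=1$. Then \eqref{EL} becomes
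\begin{equation}\label{TM}
\begin{cases}
\dv a(\nabla w)=0&\text{off }\Sigma,\\
h:=[w]\ge0&\text{on }\Sigma,\\
\mu:=-\kappa_+a_n(\nabla w_+)=-\kappa_-a_n(\nabla w_-)\ge0&\text{on }\Sigma,\\
h\mu=0&\text{on }\Sigma .
\end{cases}
\end{equation}
Here $h=f_+-f_-$, and $\mu$ is a positive multiple of $|\nabla u^+|^p-\lambda_+^p$. Put
\[
Z=\{x\in\Sigma: h(x)=\mu(x)=0\}.
\]
Branching points correspond to $\partial\{h>0\}$, which is contained in $Z$ and misses the interior of $Z$. Near a point of $\Sigma\setminus Z$, system \eqref{TM} is either a pair of Neumann problems or a transmission problem, so $w_\pm$ are smooth there.

If $x\in Z$, then $\nabla h(x)=0$ and $a_n(\nabla w_\pm(x))=0$. Hence $\nabla w_\pm(x)$ have a common value $\xi_x$. Write $Da(\xi_x)=L_xL_x^T$ with $L_x$ upper triangular with positive diagonal. Then $L_x$ preserves both half-spaces, and
\[
w^x(z)=w(x+L_xz)-w(x)-\xi_x\cdot L_xz
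\]
solves \eqref{TM} for the field $L_x^{-1}\big(a(\xi_x+L_x^{-T}\cdot)-a(\xi_x)\big)$. The data of $w^x$ are $h(x+L_x\cdot)$ and $\mu(x+L_x\cdot)/(L_x)_{nn}$. These fields are analytic gradient fields, uniformly in $x$. When $0\in Z$ we replace $w$ by $w^0$, and so assume
\begin{equation}\label{norm}
w(0)=0,\quad\nabla w(0)=0,\quad F(0)=0,\quad a(0)=0,\quad Da(0)=I .
\end{equation}
We may also raise the dimension by adding a variable on which $w$ does not depend.

\subsection{Linear estimates}
A \emph{Signorini solution} is a harmonic function $V$ in $B_R^+$ with $V\ge0$, $\partial_nV\le0$ and $V\partial_nV=0$ on $B_R'$. We use four known facts.

\smallskip\noindent\textbf{(F1)} \cite{AC,PSU} A Signorini solution satisfies $\|V\|_{C^{1,1/2}(B^+_{R'})}\le C\|V\|_{L^2(B^+_R)}$ for $R'<R$, and the even extension of $V^2$ is subharmonic. For $y\in\Sigma$, with $V$ extended evenly, let
\[
I_V(y,t)=\frac{t\int_{B_t(y)}|\nabla V|^2}{\int_{\partial B_t(y)}V^2}.
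\]
Then $t\,\partial_t\log\big(t^{1-n}\int_{\partial B_t(y)}V^2\big)=2I_V$ and
\begin{equation}\label{Alm}
\partial_tI_V=\frac2t\,\frac{\int_{\partial B_t(y)}\big((z-y)\cdot\nabla V-I_VV\big)^2}{\int_{\partial B_t(y)}V^2}.
\end{equation}

\smallskip\noindent\textbf{(F2)} Let $0<\gamma<1/2$, and let $W\in C^1$ solve
\begin{equation}\label{Sb}
\dv(\nabla W+b)=0\ \text{ in }B_1^+,\qquad\min\{W,-(\nabla W+b)_n\}=0\ \text{ on }B_1'.
\end{equation}
Then $\|W\|_{C^{1,\gamma}(B^+_{1/2})}\le C(\|W\|_{L^\infty}+\|b\|_{C^\gamma})$. To see this, subtract a $C^{1,\gamma}$ solution $Y$ of
\begin{equation}\label{Nb}
\dv(\nabla Y+b)=0,\qquad(\nabla Y+b)_n=0\ \text{ on }\Sigma,
\end{equation}
and reflect evenly. One obtains the thin obstacle problem with a $C^{1,\gamma}$ obstacle, to which \cite[Theorem 1]{RS} applies.

\smallskip\noindent\textbf{(F3)} \cite{Mo} Under the conditions on $a$ in \eqref{norm}, solutions $T,T'$ of $\dv a(\nabla T)=0$ in $B_1$ with small gradients extend holomorphically to a fixed ball $\cB_c$, and
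\[
\sup_{\cB_c}|\nabla T-\nabla T'|\le C\sup_{B_1}|\nabla T-\nabla T'| .
\]
The analogous bound holds for linear elliptic equations with holomorphic coefficients and right-hand side.

\smallskip\noindent\textbf{(F4)} \cite{ARRV} If $U$ is harmonic in $B_8^+$, $|U|\le1$, and $|U|+|\nabla U|\le s$ on $B_8'$, then $|U|\le Cs^\vartheta$ in $B_4^+$, with $\vartheta=\vartheta(n)>0$.

\section{Optimal regularity of the free boundary}

\begin{proof}[Proof of Theorem \ref{T1}]
It suffices to prove that $w\in C^{1,1/2}$ near a point $0\in Z$. In Steps 1 and 2 we fix $x\in Z$ near $0$ and write $w$ for $w^x$. The constants do not depend on $x$.

\textbf{Step 1:} $|\nabla w(z)|\le C_\gamma|z|^\gamma$ for every $\gamma<1/2$.

Let $\omega(r)=\|w_r\|_{C^{1,\eta}(B_1)}\le Cr^\eta$. In $B_1^+$ put
\[
W(z)=w_r(z)-w_r(\bar z),\qquad Y(z)=\kappa_+w_r(z)+\kappa_-w_r(\bar z).
\]
Since $a(\xi)-\xi=O(|\xi|^2)$, these functions solve \eqref{Sb} and \eqref{Nb} respectively, with fields of $C^\eta$ norm at most $C\omega(r)^2$. Every $C^1$ limit of $(W,Y)/\omega(r)$ as $r\to0$ consists of a Signorini solution and an even harmonic function, both vanishing to first order at $0$. By (F1) they are bounded by $C|z|^{3/2}$. Applying (F2) and the Schauder estimate in $B_{2\theta}^+$ gives
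\[
\omega(\theta r)\le(C\theta^{1/2}+o(1))\,\omega(r)\qquad\text{as }r\to0,
\]
uniformly in $x$. Choose $\theta$ with $2C\theta^{1/2}\le\theta^\gamma$ and iterate.

\textbf{Step 2:} $\int_{\partial B_r}w^2\le Cr^{n+2}$.

We use Weiss-type energies as in \cite{GP}. Let $\kappa=\kappa_\pm$ in $B_r^\pm$, $\mathsf D=\int_{B_r}\kappa|\nabla w|^2$ and $\mathsf H=\int_{\partial B_r}\kappa w^2$. Apply the divergence theorem in both half-balls to $\kappa wa$ and to $\kappa(zF-(z\cdot\nabla w)a)$, where $a$ and $F$ are evaluated at $\nabla w$. The terms on $\Sigma$ are $\mu h$ and $\mu\,z\cdot\nabla h$, and both vanish. Step 1 with $\gamma=2/5$ then gives
\[
\mathsf D=\int_{\partial B_r}\kappa w\,\partial_rw+O(r^{n+6/5}),\qquad
r\mathsf D'=(n-2)\mathsf D+2r\int_{\partial B_r}\kappa(\partial_rw)^2+O(r^{n+6/5}).
\]
For $1\le s\le3/2$, the function $\mathsf W_s=r^{2-n-2s}\mathsf D-sr^{1-n-2s}\mathsf H$ therefore satisfies
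\[
\mathsf W_s'=2r^{2-n-2s}\int_{\partial B_r}\kappa\Big(\partial_rw-\frac{sw}r\Big)^2+O(r^{-4/5}),
\]
uniformly in $s$. For $s<3/2$, Step 1 gives $\mathsf W_s(0+)=0$, so $\mathsf W_s\ge-Cr^{1/5}$. Letting $s\uparrow3/2$, we obtain
\[
(r^{-n-2}\mathsf H)'=\tfrac2r\mathsf W_{3/2}+O(r^{-4/5})\ge-Cr^{-4/5}.
\]
Integration from $r$ to a fixed radius proves the claim.

\textbf{Step 3.} Let $y\notin\Sigma$ be near $0$, and let $x\in Z$ realize $d=\dist(y,Z)$. The connected set $B_{d/2}(y)\cap\Sigma$ lies either in $\{h>0\}$ or in $\{\mu>0\}$. In the corresponding region $w^x$ thus solves Neumann problems or a transmission problem. These can be read as linear homogeneous problems with piecewise H\"older coefficients, and so can the problems for the tangential difference quotients. Step 2, the Schauder estimates and the equation give $|D^2w(y)|\le Cd^{-1/2}\le C|y_n|^{-1/2}$. Hence $\nabla w_\pm\in C^{1/2}$ up to $\Sigma$.
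\end{proof}

\section{Unique continuation at branching points}\label{S:uc}

We measure the size of the data by
\[
\delta(r)=\sup_{B_r'}\big(h/r+|\nabla h|+\mu\big).
\]
Theorem \ref{T3} follows from the next lemma. It is essential that $\theta$ and $C_0$ do not depend on $\tau$.

\begin{lemma}[Propagation of smallness]\label{L:key}
Let $n\ge3$ be odd, $a(0)=0$ and $Da(0)=I$. There are $\theta\in(0,1/4)$ and $C_0\ge4$ with the following property. For each $\tau\in(0,1)$ there are $\epsilon>0$ and $N_0$ such that, if $w$ solves \eqref{TM} in $B_1$ with $\|\nabla w\|_{C^{1/2}(B_1)}\le\epsilon$, if $N\ge N_0$ is odd, and if
\[
\delta(1)\le e^{-\tau N},\qquad\delta(r)\le r^{C_0N}\quad\text{for some }r\in(0,\theta],
\]
then $\delta(\theta)\le e^{-N}$.
\end{lemma}

\begin{proposition}\label{P:uc}
Let $w\in C^{1,1/2}$ solve \eqref{TM} near $0\in Z$. If $\liminf_{r\to0}r^{-N}\delta(r)=0$ for every $N$, then $h=\mu=0$ near $0$.
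\end{proposition}

\begin{proof}
We may assume \eqref{norm} and that $n\ge3$ is odd. Choose $K\ge1$ with $(1+\theta/8)^K\ge4C_0\log(4/\theta)$, and let $\tau=2^{-K}/4$. After rescaling, $\|\nabla w\|_{C^{1/2}(B_1)}$ is as small as we wish, and Lemma \ref{L:key} applies in every ball of $B_1$ centered on $\Sigma$.

Put $f=|\nabla h|+\mu$ and $d(x)=1-|x|$, and suppose that $f\not\equiv0$ in $B_1'$. Then $t_*=\inf_{B_1'}d^{-K}\log(1/f)$ is finite and is attained at some $x_0\in B_1'$. Let $d_0=d(x_0)$ and $\phi=t_*d_0^K=\log(1/f(x_0))$. The number $\phi$ is as large as we wish. We have $f\le e^{-t_*d^K}$. Integrating $\nabla h$ along rays from $0$ gives $h\le d\,e^{-t_*d^K}$ wherever $t_*d^K\ge1$.

\textbf{Case 1:} $|x_0|\le\theta/4$. Apply the lemma in $B_{1/2}$ with $N\in[2t_*,3t_*]$. The first hypothesis holds because $\delta(1/2)\le Ce^{-2^{-K}t_*}$. The second holds by assumption. We get $f(x_0)\le e^{-2t_*}<e^{-\phi}$, a contradiction.

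\textbf{Case 2:} $|x_0|>\theta/4$. Apply the lemma in the ball of radius $d_0/2$ centered at $x_1=x_0-\theta d_0x_0/(4|x_0|)$, with $N\in[2\phi,3\phi]$ and $r=\theta/4$. On this ball $d_0/2\le d\le2d_0$, and on the inner ball $d\ge(1+\theta/8)d_0$. The rescaled data therefore satisfy
\[
\delta(1)\le Ce^{-2^{-K}\phi}\le e^{-\tau N},\qquad\delta(r)\le Ce^{-(1+\theta/8)^K\phi}\le r^{C_0N}.
\]
Since $|x_0-x_1|<\theta d_0/2$, we get $f(x_0)\le e^{-2\phi}$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
At a branching point $h$ does not vanish identically near $0$. Thus $\delta(r)\ge r^N$ for some $N$ and all small $r$. Since $h\in C^{1,1/2}$, interpolation turns this into a polynomial lower bound for $\sup_{B_r'}(h+\mu)$.
\end{proof}

\subsection{Potentials}
Let $n\ge3$ be odd and $m=n-1$. Let $A$ be a symmetric matrix that is holomorphic in $\cB_R$, real at real points, and satisfies $|A-I|\le\epsilon$. Put $\mathcal L=\dv(A\nabla\,\cdot)$. The radius $R=R(n)$ is a large constant, fixed in Appendix \ref{A:moment}. The next lemma is Hadamard's construction \cite{Ha}; we check the uniform bounds in Appendix \ref{A:had}.

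\begin{lemma}\label{L:had}
For $\epsilon\le\epsilon_0(n)$ there is a solution of $\mathcal L_xE(x,y)=\delta_y$ of the form
\[
E=-c_nU\,\Gamma^{1-n/2},\qquad\Gamma=\sum\Gamma_{ij}(x,y)(x-y)_i(x-y)_j .
\]
Here $U$ and $\Gamma_{ij}$ are holomorphic in $\cB_{cR}\times\cB_{cR}$, and $|U-1|+|\Gamma_{ij}-\delta_{ij}|\le C\epsilon$. The constants $c,C$ depend only on $n$.
\end{lemma}

For functions $g,\nu$ on $\Sigma$ and a vector field $q$, all supported in $B_1$, define
\[
v=\cP[g,\nu,q]=\int_\Sigma\big(\nu E-g\,(A\nabla_yE)_n\big)\,dy'+\int q\cdot\nabla_yE\,dy .
\]
Then $[v]=g$ and $\dv(A\nabla v+q)=\nu\delta_\Sigma$. The Schauder estimate for transmission problems gives
\begin{equation}\label{Sch}
\|v\|_{C^{1,1/3}(B_1)}\le C\Theta,\qquad\Theta:=\|g\|_{C^{1,1/3}}+\|\nu\|_{C^{1/3}}+\|q\|_{C^{1/3}}.
\end{equation}
For $A=I$ this holds in every dimension $n\ge3$, and it lets us remove part of the jumps of $w$. Note that $\dv a(\nabla w)=\bar\kappa\mu\,\delta_\Sigma$, where $\bar\kappa=1/\kappa_--1/\kappa_+\in(-1,1)$.

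\begin{lemma}\label{L:jump}
Let $n\ge3$, $a(0)=0$, $Da(0)=I$ and $\varphi\in C_c^\infty(B_1')$. Suppose that $\|\nabla w\|_{C^{1/3}(B_1)}$ and $s=\|\varphi h\|_{C^{1,1/3}}+\|\varphi\mu\|_{C^{1/3}}$ are small. Then there is $w^\varphi$ with $\|w^\varphi-w\|_{C^{1,1/3}(B_1)}\le Cs$ such that, in $B_{1/2}$,
\[
[w^\varphi]=(1-\varphi)h,\qquad\dv a(\nabla w^\varphi)=(1-\varphi)\bar\kappa\mu\,\delta_\Sigma .
\]
\end{lemma}

\begin{proof}
Let $b(\xi)=a(\xi)-\xi$, and let $\psi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. By \eqref{Sch} with $A=I$, the map
\[
v\mapsto\cP\big[\varphi h,\ \bar\kappa\varphi\mu,\ \psi\,(b(\nabla w)-b(\nabla w-\nabla v))\big]
\]
is a contraction of a ball of radius $Cs$ in $C^{1,1/3}(B_1)$. Take $w^\varphi=w-v$ for its fixed point $v$.
\end{proof}

For $f$ analytic near $0$, let $f_j$ be its homogeneous Taylor term of degree $j$. Put $|f_j|=\max|f_j|$ over the real unit sphere, and $f_{\le N}=\sum_{j\le N}f_j$. Given $N$, $\rho\le1/4$ and $\beta\in\{\frac16,\frac14,\frac13\}$, set
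\begin{align*}
\|f\|_\beta&=\sum_{j=1}^N|f_j|\rho^{j-\beta}+\rho^N\int_{B_1}|f-f_{\le N}|\,|x|^{-N-\beta-n}dx,\\
M_\beta(g,\nu)&=\rho^N\int_\Sigma\big(|g|+|y||\nu|\big)|y|^{-N-\beta-n}dy'.
\end{align*}
Both quantities increase with $\beta$. We need two linear estimates. The first allows a small exponential loss in $N$, and is proved in Appendix \ref{A:pot}.

\begin{lemma}\label{L:pot}
For each $\ell>0$ there is $C_\ell$ such that the following holds if $\epsilon$ is small and $N$ is large, depending on $\ell$. Let $g,\nu$ vanish near $0$, and let $q$ be analytic near $0$ with $q(0)=0$. Then for $\beta<\beta'$,
\[
\|\nabla\cP[g,\nu,q]\|_\beta\le C_\ell e^{\ell N}\big(\Theta+M_{\beta'}(g,\nu)+\|q\|_{\beta'}\big).
\]
\end{lemma}

The second estimate has no loss and provides the sign. Fix a smooth radial cutoff $\chi$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. For $f$ continuous on $B_1'$ and analytic near $0$, put
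\[
\Lambda(f)=\int_\Sigma(\chi f-f_{\le N})\,|x|^{-\sigma}dx',\qquad\sigma=N+m+\tfrac14 .
\]
The following is proved in Appendix \ref{A:moment}.

\begin{lemma}\label{L:moment}
There are $c_1,C>0$, depending only on $n$, such that the following holds for $\epsilon\le\epsilon_0(n)$ and odd $N$. If $g,\nu$ are supported in $B'_{c_1}\setminus\{0\}$ and $v=\cP[g,\nu,0]$, then
\[
\Lambda\big((A\nabla v_+)_n\big)=\int_\Sigma(g\,\Phi_1+\nu\,\Phi_0)\,dy',
\]
where
\[
\Phi_1\ge C^{-1}|y|^{-\sigma-1}-C^N,\qquad\big|\Phi_0-\tfrac12|y|^{-\sigma}\big|\le\tfrac14|y|^{-\sigma}+C^N .
\]
\end{lemma}

\subsection{Proof of Lemma \ref{L:key}}
Constants without a subscript $\ell$ are independent of $\tau$, $N$, $r$ and $\rho$.

\textbf{Step 1: Linearization.} Apply Lemma \ref{L:jump} twice. A cutoff equal to $1$ on $B'_{1/2}$ gives a function $T$ without jumps in $B_{1/2}$. A cutoff $\varphi$ with values in $[0,1]$, equal to $1$ on $B'_{r/2}$ and supported in $B_r'$, gives a function $\tilde w$ with data $\tilde h=(1-\varphi)h$ and $\tilde\mu=(1-\varphi)\mu$. Interpolating the hypotheses with the $C^{1,1/2}$ bound, we get for large $N$
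\begin{equation}\label{close}
\|\tilde w-w\|_{C^{1,1/3}}\le r^{C_0N/4},\qquad\|\tilde w-T\|_{C^{1,1/3}}\le\delta_*:=e^{-\tau N/4}.
\end{equation}
The function $\tilde w$ is analytic near $0$. Let $\xi_0=\nabla(\tilde w-T)(0)$, and let $V$ be $\tilde w-T$ minus its affine Taylor polynomial at $0$. With $A=Da(\nabla T+\xi_0)$, write
\begin{equation}\label{lin}
a(\nabla\tilde w)=a(\nabla T+\xi_0)+A\nabla V+Q(x,\nabla V).
\end{equation}
By (F3), $Q$ is holomorphic and $Q(x,\xi)=O(|\xi|^2)$. We dilate by a fixed large factor, which affects only the constants. After that, $A$ is holomorphic in $\cB_R$ with $|A-I|\le C\epsilon$, and $\dv a(\nabla T+\xi_0)=O(\delta_*)$ in $\cB_R$.

Let $\psi$ be a cutoff supported in $B_{c_1}$ and equal to $1$ on $B_{c_1/2}$. Define
\[
q=\psi\,Q(x,\nabla V),\quad V_1=\cP[\psi\tilde h,\bar\kappa\psi\tilde\mu,0],\quad V_2=\cP[0,0,q],\quad V_0=V-V_1-V_2 .
\]
The quantity $\Theta$ is at most $C\delta_*$ for $V_1$ and at most $C\delta_*^2$ for $V_2$. The function $V_0$ has no jumps in $B_{c_1/2}$ and solves $\mathcal LV_0=-\dv a(\nabla T+\xi_0)$ there. It is therefore holomorphic and $O(\delta_*)$ in a fixed complex ball.

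For $\rho$ below a small constant, put
\[
X=\|\nabla V\|_{1/6},\qquad M=M_{1/4}(\psi\tilde h,\psi\tilde\mu).
\]
We have $\|\nabla V_0\|_{1/6}\le C\delta_*$, so Lemma \ref{L:pot} gives
\begin{equation}\label{X}
X\le C_\ell e^{\ell N}\big(\delta_*+M+\|q\|_{1/3}\big).
\end{equation}

\textbf{Step 2: The nonlinear term.} We claim that, if $X$ is below a small constant,
\begin{equation}\label{q}
\|q\|_{1/3}\le C(X+\delta_*)^2 .
\end{equation}
Let $\Pi=(\nabla V)_{\le N}$. Since $\Pi(0)=0$, we have $\sum|\Pi_j|\rho^j\le X\rho^{1/6}$, and $|\Pi|\le X|x|^{1/6}$ in $B_\rho$. The norm $\sum_j|f_j|\rho^j$ is submultiplicative. Hence $\hat q=Q(x,\Pi)$ satisfies $\sum_j|\hat q_j|\rho^j\le CX^2\rho^{1/3}$. Also $q_{\le N}=\hat q_{\le N}$, which bounds the sum in $\|q\|_{1/3}$. Since $|\nabla V|\le C\delta_*|x|^{1/3}$, we have in $B_\rho$
\[
|q-q_{\le N}|\le C(X+\delta_*)|x|^{1/6}|\nabla V-\Pi|+CX^2\rho^{1/3}(|x|/\rho)^{N+1}.
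\]
Outside $B_\rho$ we have $|q|\le C\delta_*^2|x|^{2/3}$ and $|q_{\le N}|\le CX^2\rho^{1/3}(|x|/\rho)^N$. Integration gives \eqref{q}.

\textbf{Step 3: The moments.} Put $J=A\nabla V_2+q$, which is divergence free. On $\Sigma$, \eqref{lin} reads
\begin{equation}\label{bc}
-\tilde\mu/\kappa_++e=g_0+(A\nabla V_{1,+})_n+J_{+,n},
\end{equation}
where
\[
e=a_n(\nabla\tilde w_+)+\tilde\mu/\kappa_+,\qquad g_0=\big(a(\nabla T+\xi_0)+A\nabla V_0+(1-\psi)Q\big)_{+,n}.
\]
We apply $\Lambda$ to each term.

The function $g_0$ is bounded, and it is holomorphic and bounded in a fixed complex ball. Hence $|\Lambda(g_0)|\le C^N$.

By \eqref{TM} and \eqref{close}, $|e|\le Cr^{C_0N/4}$ on $B_1'$. By (F3), $e$ is holomorphic and bounded in $\cB_{cr}$. The two-constants theorem on complex lines gives $|e_j|\le C(C/r)^jr^{\vartheta C_0N}$ with a fixed $\vartheta>0$. We choose $C_0\ge4$ with $\vartheta C_0\ge2$. Then $|\Lambda(e)|\le C^N$.

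The field $J-J_{\le N}$ is divergence free and is $O(|x|^{N+1})$ near $0$. Test it with $\chi|x|^{-\sigma}$ in $B_1^+$. Since $\sigma+1=N+\frac14+n$, we get
\[
\rho^N|\Lambda(J_{+,n})|\le CN\big(\|J\|_{1/4}+|J(0)|\big).
\]
The Taylor terms of $A$ satisfy $|A_j|\le C2^{-j}$, so $\|Af\|_{1/4}\le C(\|f\|_{1/4}+|f(0)|)$. Lemma \ref{L:pot}, \eqref{Sch} and \eqref{q} now give
\[
\rho^N|\Lambda(J_{+,n})|\le C_\ell e^{2\ell N}(X+\delta_*)^2 .
\]

Finally, $\Lambda(\tilde\mu)=\int\psi\tilde\mu|y|^{-\sigma}+O(C^N)$. Move this term to the right of \eqref{bc} and use Lemma \ref{L:moment}. The coefficient of $\int\psi\tilde\mu|y|^{-\sigma}$ is at least $1/\kappa_++\bar\kappa/2-1/4=1/4$. The coefficient of $\int\psi\tilde h|y|^{-\sigma-1}$ is at least $C^{-1}$. As $\tilde h,\tilde\mu\ge0$, we conclude that
\begin{equation}\label{M}
M\le(C_2\rho)^N+C_\ell e^{2\ell N}(X+\delta_*)^2,
\end{equation}
with $C_2$ independent of $\ell$.

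\textbf{Step 4: Conclusion.} Fix a small $\rho_0\le1/(eC_2)$, independent of $\tau$, and take $\ell=\tau/100$. For $\rho\le\rho_0$, and as long as $X$ is small, \eqref{X}, \eqref{q} and \eqref{M} give
\[
X\le C_\ell e^{3\ell N}(\delta_*+X^2).
\]
The quantity $X$ is continuous in $\rho$ and tends to $0$ with $\rho$. For large $N$ we have $4C_\ell^2e^{6\ell N}\delta_*<1$. By continuity, $X\le2C_\ell e^{3\ell N}\delta_*$ for all $\rho\le\rho_0$. Then \eqref{M} gives $M\le1$ at $\rho=\rho_0$.

We return to the original scale and add the part of the data removed by $\varphi$. For $\theta$ small and $r\le\theta$, this gives $\int_{B'_{2\theta}}(h+\mu)\le(C\theta)^N$. Interpolation with the $C^{1,1/2}$ bound yields $\delta(\theta)\le C_\theta(C\theta)^{\vartheta'N}$ with $\vartheta'=\vartheta'(n)>0$. We fix $\theta$ so that $(C\theta)^{\vartheta'}\le e^{-2}$. The lemma follows for large $N$. \qed

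\section{Size of the branching set}

In this section $n\ge3$ and $k=n-2$. We assume \eqref{norm} and that $0$ is not an interior point of $Z$. By Theorem \ref{T1}, $|L_x-L_y|\le C|x-y|^{1/2}$ on $Z$, and $L_0=I$.

Let $\mathcal V_K$ be the set of Signorini solutions in $B_{32}^+$ with $|V|\le K$ and $\int_{\partial B_1}V^2=1$. It is compact in $C^1(\overline{B_{16}^+})$, and none of its elements vanishes on an open set. Consequently, for $y\in B_2'$ and $\lambda\le t\le1$, the integral $\int_{\partial B_t(y)}V^2$ is bounded below and $I_V(y,t)$ is bounded above, in terms of $K$ and $\lambda$.

\begin{proposition}[Frequency]\label{P:freq}
There are $r_1,\gamma,K>0$ with the following property. Call the numbers $2^{-j}r_1$, $j\ge0$, dyadic, and put $Z_1=Z\cap B_{r_1}$. For $x\in Z_1$ and dyadic $r$ there are $\cN(x,r)\in[0,K]$ and $V^{x,r}\in\mathcal V_K$ such that:
\begin{enumerate}
\item[(i)] $\cN(x,r)-\cN(x,r/2)\ge r^\gamma$;
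\item[(ii)] if $y\in Z_1$, $|y-x|\le r$, $\hat y=L_x^{-1}(y-x)/r$, and $s\in[\lambda r,r]$ is dyadic, then $V=V^{x,r}$ satisfies
\[
|V(\hat y)|+|\partial_nV(\hat y)|+|\cN(y,s)-I_V(\hat y,s/r)|\le C_\lambda r^\gamma .
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{P:freq}}
Let $(h_{x,r},\mu_{x,r})$ be the data of $(w^x)_r$. Fix a small $t_0$, and for an integer $d\ge1$ define
\begin{gather*}
S(x,r)=\|h_{x,r}\|_{C^{1,1/3}(B_1')}+\|\mu_{x,r}\|_{C^{1/3}(B_1')},\\
S_d(x,r)=r^d+\sup_{r\le t\le t_0}(r/t)^dS(x,t).
\end{gather*}
By inclusion of balls, $S_d(y,s)\le C_{d,\lambda}S_d(x,r)$ whenever $|y-x|\le r$ and $\lambda r\le s\le r$. Below, $\gamma>0$ is a dimensional exponent that may decrease from line to line.

\textbf{Step 1: Approximation.} For small $r$ we construct a Signorini solution $V_{x,r}$ in $B_{32}^+$, independent of $d$. With $\mathsf m(x,r)^2=\int_{\partial B_1}V_{x,r}^2$, it satisfies
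\begin{gather}
|V_{x,r}|\le C_dS_d(x,r),\qquad S(x,r/2)\le C\mathsf m(x,r)+C_dr^{1/2}S_d(x,r),\label{ap1}\\
\|V_{x,r}-h_{x,r}\|_{C^1(B_{16}')}+\|\partial_nV_{x,r}+\mu_{x,r}\|_{C^0(B_{16}')}\le C_dr^\gamma S_d(x,r).\label{ap2}
\end{gather}

Lemma \ref{L:jump}, applied to $w^x$ in $B_{2t}$, gives a solution $T^t$ without jumps in $B_t$. Let $g^t=a_n(\nabla T^t)|_\Sigma$, where $a$ is the field of $w^x$. Then $|g^t|\le CS(x,2t)$ on $B_t'$. By (F3), $|g^t-g^{2t}|\le CS(x,4t)$ in $\cB_{ct}$.

Take $t=R_1r$ with $R_1$ a large constant. Write $g^t$ as a telescoping sum over the scales $2^jt$ up to a scale comparable to $t_0$. By Cauchy's estimates, in $\cB_{ct/2}$,
\[
|g^t-g^t_{\le d}|\le C_d\Big(r^{d+1}+\sum_j2^{-j(d+1)}S(x,2^{j+2}t)\Big)\le C_dS_d(x,r).
\]
The polynomial $g^t_{\le d}$ is then bounded by $C_dS_d$ at real points of this ball, and hence at complex points. So $g=g^t(r\,\cdot)$ is bounded by $C_dS_d$ in $\cB_{cR_1/2}$. For $R_1$ large, the series
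\[
G=\sum_{j\ge0}(-1)^j\frac{z_n^{2j+1}}{(2j+1)!}(\Delta')^jg
\]
defines a harmonic function in $B_{128}$ with $G=0$ and $\partial_nG=g$ on $\Sigma$, and $|G|\le C_dS_d$.

Let $v=(w^x-T^t)_r$ and $W(z)=v(z)-v(\bar z)+2G(z)$ in $B_{64}^+$. The gradients of $(w^x)_r$ and $(T^t)_r$ are $O(r^{1/2})$ in $C^{1/3}$, and $\|v\|_{C^{1,1/3}}\le C_dS_d$. Therefore
\[
\dv(\nabla W+b)=0,\qquad W=h_{x,r}\ \text{ and }\ (\nabla W+b)_n=-\mu_{x,r}\ \text{ on }\Sigma,
\]
with $\|b\|_{C^{1/3}}\le C_dr^{1/2}S_d$.

Let $Y$ solve \eqref{Nb} in $B_{48}^+$ with $\|Y\|_{C^{1,1/3}}\le C\|b\|_{C^{1/3}}$. Then $W-Y$ solves the thin obstacle problem with obstacle $-Y$. Let $V_{x,r}$ be the Signorini solution with boundary values $W-Y+\sup|Y|$. By comparison, $|V_{x,r}-W|\le2\sup|Y|$. Now \eqref{ap1} follows from (F1) and (F2), and \eqref{ap2} follows by interpolation.

\textbf{Step 2: Compatibility.} Let $y\in Z$, $|y-x|\le r$ and $\lambda r\le s\le r$. Since $L_x^{-1}L_y=I+O(r^{1/2})$, \eqref{ap2} shows that the Cauchy data of $V_{y,s}$ and of $\frac rsV_{x,r}(\hat y+\frac sr\,\cdot)$ on $B_8'$ differ by at most $C_{d,\lambda}r^\gamma S_d(x,r)$. By (F4), (F1) and interpolation,
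\begin{equation}\label{comp}
\big\|V_{y,s}-\tfrac rsV_{x,r}(\hat y+\tfrac sr\,\cdot)\big\|_{C^1(B_2^+)}\le C_{d,\lambda}r^\gamma S_d(x,r).
\end{equation}

\textbf{Step 3: A first scale.} By Proposition \ref{P:uc}, $t^{-d_0}S(0,t)\to\infty$ as $t\to0$, for some $d_0$. Hence there are arbitrarily small $r_1$ with $S_{d_0}(0,r_1)\le CS(0,r_1/2)$, where $C$ is independent of $r_1$. For these, \eqref{ap1} gives $S_{d_0}(0,r_1)\le C\mathsf m(0,r_1)$. Put $I(x,r)=I_{V_{x,r}}(0,1)$. By \eqref{comp} and the compactness noted above,
\[
S_{d_0}(x,r_1)\le K_1\mathsf m(x,r_1),\qquad I(x,r_1)\le K_1\qquad(x\in Z_1),
\]
with $K_1$ independent of $r_1$.

\textbf{Step 4: All smaller scales.} Fix $d\ge\max\{d_0,K_1+1\}$, and note that $S_d\le S_{d_0}$. We claim that
\begin{equation}\label{doub}
S_d(x,r)\le K_2\mathsf m(x,r)
\end{equation}
for all $x\in Z_1$ and all dyadic $r$, provided $K_2$ is large and then $r_1$ is small.

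Suppose that \eqref{doub} holds at the dyadic scales $t\in[r,r_1]$. By \eqref{comp} and \eqref{Alm},
\begin{equation}\label{mono}
I(x,t/2)\le I(x,t)+C(K_2)t^\gamma .
\end{equation}
For small $r_1$ it follows that $I(x,t)\le K_1+1$. Then (F1) and \eqref{comp} give $\mathsf m(x,t/2)\ge2^{-d}\mathsf m(x,t)$. Also, \eqref{ap1} gives $S(x,t/2)\le C\mathsf m(x,t)$ with $C$ independent of $K_2$. Thus
\[
S_d(x,r/2)\le C_d\Big(\max_t(r/t)^d\mathsf m(x,t)+(r/r_1)^dS_d(x,r_1)\Big)\le C_d(1+K_1)\,\mathsf m(x,r/2).
\]
The last constant does not depend on $K_2$, and we take $K_2$ larger than it and than $K_1$. This proves \eqref{doub}.

Put $V^{x,r}=V_{x,r}/\mathsf m(x,r)$ and $\cN(x,r)=I(x,r)+C_*r^\gamma$ with $C_*$ large. Then (i) follows from \eqref{mono}, and (ii) from \eqref{ap2}, \eqref{comp} and \eqref{doub}. \qed

\subsection{Consequences of frequency pinching}
All radii in the next three lemmas are dyadic and sufficiently small.

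\begin{lemma}\label{L:flat}
For $x\in Z_1$ there is an affine $k$-plane $P\subset\Sigma$ such that
\[
\dist(y,P)^2\le Cr^2\big(\cN(y,8r)-\cN(y,2r)\big)\qquad\text{for all }y\in Z_1\cap B_r(x).
\]
\end{lemma}

\begin{proof}
Let $V=V^{x,8r}$ and $\mathcal A=B_{3/4}^+\setminus B_{1/2}$. Let $\pi$ be the orthogonal projection of $L^2(\mathcal A)$ onto $V^\perp$. We have $|\hat y|\le1/4$, so $\mathcal A\subset B_1(\hat y)\setminus B_{1/4}(\hat y)$. By \eqref{Alm} and Proposition \ref{P:freq},
\[
\|\pi((z-\hat y)\cdot\nabla V)\|^2\le C\big(I_V(\hat y,1)-I_V(\hat y,\tfrac14)\big)\le C\big(\cN(y,8r)-\cN(y,2r)\big).
\]

There is a unit vector $e\in\Sigma$ with $\|\pi\partial_eV\|\ge c$. Otherwise, letting $r\to0$, we would find $V\in\mathcal V_K$ with $V(0)=\partial_nV(0)=0$ and $\partial_eV=c_eV$ for all $e\in\Sigma$. These identities hold in $\mathcal A$, hence everywhere by analyticity. The Cauchy data of $V$ would then vanish, which is impossible.

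The affine function $l(\hat y)=\langle(z-\hat y)\cdot\nabla V,\ \pi\partial_eV\rangle/\|\pi\partial_eV\|$ satisfies $|\partial_el|\ge c$. The plane corresponding to $\{l=0\}$ has the required property.
\end{proof}

\begin{lemma}\label{L:span}
Given $\varepsilon>0$ and $\lambda=2^{-j}\le1/4$, there is $\varepsilon'>0$ such that the following holds for small $r$. Let $x\in Z_1$ and $\cE\subset Z_1\cap B_r(x)$, with $\cN(\cdot,8r)\le t$ on $\cE$. Suppose that $\{y\in\cE:\cN(y,\lambda r)>t-\varepsilon'\}$ does not lie within distance $\lambda r$ of any affine $(k-1)$-plane. Then $\cN(\cdot,\lambda r)\ge t-\varepsilon$ on $\cE$.
\end{lemma}

\begin{proof}
Suppose not, and let $\varepsilon',r\to0$. A subsequence of the $V^{x,8r}$ converges to some $V\in\mathcal V_K$, and the values $t$ converge to a limit, still denoted by $t$. There are affinely independent points $y_0,\dots,y_k$ with $I_V(y_i,\cdot)=t$ on $[\lambda/8,1]$. There is also a point $y$ with $V(y)=\partial_nV(y)=0$ and $I_V(y,\lambda/8)\le t-\varepsilon$.

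By \eqref{Alm} and analyticity, $(z-y_i)\cdot\nabla V=tV$ in $B_{32}^+$. So $V$ is invariant along the plane $P$ through the $y_i$, and is $t$-homogeneous about each point of $P$. If $y\notin P$, the Cauchy data of $V$ vanish on one side of $P$, which is impossible. If $y\in P$, then $I_V(y,\cdot)\equiv t$, a contradiction.
\end{proof}

For a measure $\nu$ on $\Sigma$, let
\[
\beta_\nu(y,s)^2=s^{-k-2}\inf_P\int_{B_s(y)}\dist(\cdot,P)^2d\nu,
\]
where $P$ ranges over affine $k$-planes. We use two theorems.

\emph{Discrete Reifenberg theorem} \cite[Theorem 3.4]{NV}. There are dimensional constants $c_R,C_R$ with the following property. Let $B_{s_i}(x_i)\subset B_2$ be disjoint and $\nu=\sum s_i^k\delta_{x_i}$. If
\[
\int_{B_r(y)}\int_0^r\beta_\nu^2\,\frac{ds}s\,d\nu\le c_Rr^k\qquad\text{for all }B_r(y)\subset B_2,
\]
then $\nu(B_1)\le C_R$.

\emph{Rectifiability criterion} \cite{AT}. Let $\cE$ be a Borel set with $\mathcal H^k(\cE)<\infty$, and let $\nu$ be the restriction of $\mathcal H^k$ to $\cE$. If $\int_0^1\beta_\nu(y,s)^2\,ds/s<\infty$ for $\nu$-a.e.\ $y$, then $\cE$ is $k$-rectifiable.

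\begin{lemma}\label{L:pack}
There is $\varepsilon>0$ with the following property. Let $B_{s_i}(x_i)$ be finitely many disjoint balls with $s_i\le r$, centered at points of $Z_1$ that lie in one ball of radius $r$. If $\cN(x_i,16r)-\cN(x_i,s_i)\le\varepsilon$ for all $i$, then $\sum s_i^k\le C_Rr^k$.
\end{lemma}

\begin{proof}
Let $\mathsf M(t)$ be the supremum of $s^{-k}\sum\{s_i^k:x_i\in B_s(y),\ s_i\le s\}$ over all $y$ and all $s\le t$. Then $\mathsf M(t)=0$ for small $t$, and $\mathsf M(8t)\le C(\mathsf M(t)+1)$. It suffices to show that $\mathsf M(t/2)\le C_R$ implies $\mathsf M(t)\le C_R$, for $t\le r$.

Let $\nu$ be the measure of the subfamily with centers in a ball of radius $t'\le t$ and with $s_i\le t'$. If $\beta_\nu(z,s)\ne0$, then $B_s(z)$ contains at least two centers, and so $s_i\le2s$ for all centers in it. Apply Lemma \ref{L:flat} at the dyadic scale $s'\in[s,2s)$, and exchange the order of summation. For $s\le\tau\le2t'$ this gives
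\[
\int_{B_\tau(y)}\beta_\nu(\cdot,s)^2d\nu\le C\,\mathsf M(4t)\sum_{x_i\in B_{2\tau}(y),\ s_i\le2s}s_i^k\big(\cN(x_i,8s')-\cN(x_i,2s')\big).
\]
Integrating against $ds/s$ over $(0,\tau)$, we get at most $C\varepsilon\,\mathsf M(4t)^2\tau^k$. This is at most $c_R\tau^k$ if $\varepsilon$ is small. The discrete Reifenberg theorem gives $\mathsf M(t)\le C_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\varepsilon$ from Lemma \ref{L:pack} and a small $\lambda$, chosen below. Take $\varepsilon'$ from Lemma \ref{L:span}, and let $r_2$ be so small that the three lemmas apply at radii up to $2r_2$.

Fix a dyadic $\rho\le r_2$, and let $\#\cE$ be the least number of balls of radius $\rho$ covering $\cE$. Define
\[
\cM(t)=\sup\,(\rho/r)^k\,\#\cE .
\]
The supremum is over dyadic $r\in[\rho,r_2]$ and over sets $\cE\subset Z_1$ that lie in a ball of radius $r$ and satisfy $\cN(\cdot,16r)\le t$ on $\cE$. It is finite, and it vanishes for $t<0$.

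Fix such $\cE$ and $r$. For $y\in\cE$, let $s(y)$ be the largest dyadic $s\le r$ for which one of the following holds:
\begin{enumerate}
\item[(a)] $s\le16\rho/\lambda$;
\item[(b)] $\{z\in\cE\cap B_s(y):\cN(z,\lambda s)>t-\varepsilon'\}$ lies within $\lambda s$ of a $(k-1)$-plane.
\end{enumerate}
Then $s(y)\ge\rho$. If $s(y)<r$, Lemma \ref{L:span} at scale $2s(y)$ gives $\cN(y,s(y)/2)\ge t-\varepsilon$.

Choosing points greedily in order of decreasing $s(y)$, we cover $\cE$ by balls $B_{s_i}(y_i)$, $s_i=s(y_i)$, such that the balls $B_{s_i/2}(y_i)$ are disjoint. Only boundedly many have $s_i=r$. Lemma \ref{L:pack} applies to the others. Hence $\sum s_i^k\le Cr^k$, with $C$ independent of $\lambda$.

In case (a), $\cE\cap B_{s_i}(y_i)$ is covered by $C_\lambda$ balls of radius $\rho$. Otherwise (b) holds. The set in (b) is then covered by $C\lambda^{1-k}$ balls of radius $\lambda s_i/16\ge\rho$. The rest of $\cE\cap B_{s_i}(y_i)$ is covered by $C_\lambda$ such balls, and on it $\cN(\cdot,\lambda s_i)\le t-\varepsilon'$. Summing over $i$,
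\[
\cM(t)\le C_\lambda+C\lambda\,\cM(t)+C_\lambda\,\cM(t-\varepsilon').
\]
Choose $\lambda$ with $C\lambda\le1/2$ and iterate at most $K/\varepsilon'+1$ times. We obtain $\cM(K)\le C$, independently of $\rho$. Thus $Z_1\cap B_r(x)$ is covered by $C(r/\rho)^k$ balls of radius $\rho$.

In particular, the restriction $\nu$ of $\mathcal H^k$ to $Z_1$ satisfies $\nu(B_r(x))\le Cr^k$. For each small dyadic $r$, cover $Z_1$ by balls $B_{r/2}(x_j)$, $x_j\in Z_1$, whose doubles have bounded overlap. Let $P_j$ be the planes from Lemma \ref{L:flat}, and put
\[
\mathsf d_r=r^{-2}\sum_j\chi_{B_r(x_j)}\dist(\cdot,P_j)^2 .
\]
Then $\int\beta_\nu(\cdot,r/2)^2d\nu\le C\int\mathsf d_r\,d\nu$, and $\sum_r\mathsf d_r\le CK$ on $Z_1$. By the rectifiability criterion, $Z_1$ is $k$-rectifiable.

Near any one of its points, $\BR$ is contained in a Lipschitz image of such a set $Z_1$. Since $\BR$ is closed in $D$, the theorem follows for $n\ge3$. For $n=2$, add a variable. Then $Z\times\bR$ has finite length near $0$, so $Z$ is finite near $0$.
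\end{proof}

\section{Sharpness of the results}

\begin{proof}[Proof of Proposition \ref{P:sharp}]
We may take $\lambda_\pm=1$. We first construct a planar solution by Chaplygin's hodograph method. For small $s,\theta\ge0$ let
\[
g(s)=\int_0^se^{(2-p)t}dt,\qquad u=\theta g(s),\qquad\psi=\frac{\theta^2}{2(p-1)}-\int_0^se^{(p-2)t}g(t)\,dt .
\]
Direct differentiation shows that the form $e^{i\theta}(e^{(1-p)s}d\psi+ie^{-s}du)$ is closed. Let $x_1+ix_2$ be its primitive vanishing at the origin. In terms of $\omega=(\theta/\sqrt{p-1}+is)^2$,
\[
x_1+ix_2=\tfrac12\big(\operatorname{Re}\omega+i\sqrt{p-1}\operatorname{Im}\omega\big)+O(|\omega|^{3/2}).
\]
This is a $C^1$ diffeomorphism on a small closed half-disc. In the variables $x$,
\[
\nabla u=e^s(-\sin\theta,\cos\theta),\qquad\nabla\psi=e^{(p-1)s}(\cos\theta,\sin\theta).
\]
So $|\nabla u|^{p-2}\nabla u$ is a rotated gradient, and $\Delta_pu=0$.

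The side $\theta=0$ is mapped into the negative $x_1$-axis, where $u=0$ and $|\nabla u|\ge1$. The side $s=0$ is mapped onto the curve $\frac1{p-1}\int_0^\theta te^{it}dt$, where $u=0$ and $|\nabla u|=1$. This curve is a graph $x_2=(c+o(1))x_1^{3/2}$ with $c>0$. Extend $u$ by zero down to the $x_1$-axis, then oddly in $x_2$, and then trivially in the remaining variables. The free boundaries and the branching set are as claimed.

We prove minimality in a small ball by a calibration, as in \cite{ABD}. For small $z\ne0$, let $P(x_1,z)$ be the value of $\nabla u$ at the point with first coordinate $x_1$ where $u=z$. Define
\[
\Xi^x=p|P|^{p-2}P,\qquad\Xi^z=(p-1)(|P|^p-1).
\]
The equation $\Delta_pu=0$ gives $\dv_x\Xi^x+\partial_z\Xi^z=0$ for $z\ne0$. By symmetry, $\Xi^z$ is continuous across $z=0$. Hence
\[
\int\big(\Xi^x(x,v)\cdot\nabla v-\Xi^z(x,v)\big)\,dx
\]
depends only on the boundary values of $v$.

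By truncation, we need only consider competitors with $|v|\le\sup|u|$. Where $v\ne0$, the integrand is at most $|\nabla v|^p+p-1$, by Young's inequality. Almost everywhere on $\{v=0\}$ it equals $-\Xi^z(x,0)\le0$. For $v=u$, equality holds almost everywhere in both cases. Therefore $J_{\mathrm{TP}}(u)\le J_{\mathrm{TP}}(v)$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{L:had}}\label{A:had}
By scaling we take $R=1$. Let $z=\exp_y^{-1}x$ be normal coordinates for the metric $A^{-1}$, and let $\Gamma=A(y)^{-1}z\cdot z$. The geodesic equation has holomorphic coefficients of size $O(\epsilon)$. So $z$ and $\Gamma$ are holomorphic on a fixed ball, and $\Gamma$ has the stated form.

By Gauss's lemma, $A\nabla\Gamma\cdot\nabla=2z\cdot\nabla_z$. Also $\mathcal L\Gamma=2n+O(\epsilon|z|)$. Put $\lambda_j=1-n/2+j$, which is nonzero because $n$ is odd. The series $\sum_jU_j\Gamma^{\lambda_j}$ is a formal solution if
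\[
4z\cdot\nabla_zU_0+(\mathcal L\Gamma-2n)U_0=0,\qquad
U_j=-\frac{U_0}{4\lambda_j}\int_0^1t^{j-1}\frac{\mathcal LU_{j-1}}{U_0}(tz)\,dt .
\]
Normalize $U_0=(\det A(y))^{-1/2}$ at $z=0$. Then $U_0=1+O(\epsilon)$ and $\mathcal LU_0=O(\epsilon)$.

Cauchy's estimates and induction give $|U_j|\le\epsilon\,C^j(c-|z|)^{-2j}$ for $j\ge1$. Indeed, the factor $Cj^2$ lost in applying $\mathcal L$ is recovered from $\lambda_j$ and the integral. So $U=\sum U_j\Gamma^j$ converges on a smaller fixed ball. The leading singularity gives $\mathcal L_xE=\delta_y$. \qed

\section{Proof of Lemma \ref{L:pot}}\label{A:pot}
Constants here may depend on $\ell$. It suffices to obtain the factor $e^{10\ell N}$. Let $v=\cP[g,\nu,q]$, $\Xi=\Theta+M_{\beta'}+\|q\|_{\beta'}$ and $\rho'=e^{-2\ell}\rho$. We use the inequality $|\nabla P|\le j|P|$ for homogeneous polynomials of degree $j$.

For real $x,y$ and complex $\zeta$ with $|\zeta||x|\le e^{-\ell}|y|$,
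\[
|(\zeta x-y)\cdot(\zeta x-y)|\ge(|y|-|\zeta||x|)^2\ge(1-e^{-\ell})^2|y|^2 .
\]
For small $\epsilon$, $|\Gamma(\zeta x,y)|$ is therefore bounded below by $c|y|^2$. Let $\mathcal K$ be $\nabla_x\nabla_yE$ or $|y|^{-1}\nabla_xE$. Its Taylor terms in $x$ satisfy
\begin{equation}\label{ker}
|\mathcal K_j(x,y)|\le C|y|^{-n}(e^\ell|x|/|y|)^j,
\end{equation}
and their sum is $\mathcal K$ for $|x|<e^{-\ell}|y|$. We split the sources into three parts.

\textbf{(a) The sources outside $B_\rho$.} Here $|g|\le C\Theta|y|^{4/3}$ and $|\nu|+|q|\le C\Theta|y|^{1/3}$. By \eqref{ker}, their contribution $f$ to $\nabla v$ satisfies
\begin{equation}\label{tay}
|f_j|\le Cj\,e^{\ell j}\rho^{\beta'-j}\,\Xi\qquad(j\ge1),
\end{equation}
and $f$ equals its Taylor series in $B_{\rho'}$.

\textbf{(b) The polynomial $P=q_{\le N}$ on $B_\rho$.} We show that the same conclusion holds. Let $\tilde v$ be the potential of this source; it is analytic near $0$. Put
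\[
\hat K(t;x,y)=t^{n-1}(\nabla_yE)(tx,ty).
\]
By Lemma \ref{L:had}, $\hat K$ extends holomorphically to $|t|\le1$. It is bounded by $C|x-y|^{1-n}$ for real $x,y$, and $|\hat K(t;\zeta x,y)|\le C|y|^{1-n}$ for $|\zeta x|\le e^{-\ell}|y|$.

Fix $|x|=e^{-\ell}\rho$ and $0<\zeta<1$. Splitting the integral at $|y|=\zeta\rho$ gives
\[
\tilde v(\zeta x)=\zeta\int_{B_\rho}\hat K(\zeta;x,y)\cdot P(\zeta y)\,dy+\rho\int_\zeta^1\!\!\int_{\partial B_\rho}\hat K(t;\zeta x/t,y)\cdot P(ty)\,dS\,dt .
\]
Write $\zeta=e^\omega$ and integrate along $t=e^{s\omega}$, $0\le s\le1$. The right side is then holomorphic for $\operatorname{Re}\omega<0$, and is bounded by $C(1+|\operatorname{Im}\omega|)\rho^{1+\beta'}\Xi$. It is $2\pi i$-periodic because $\tilde v$ is analytic at $0$. So $\zeta\mapsto\tilde v(\zeta x)$ is holomorphic in the unit disc and bounded by $C\rho^{1+\beta'}\Xi$. Cauchy's estimates give \eqref{tay}.

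By \eqref{tay}, parts (a) and (b) contribute at most $Ce^{2\ell N}\Xi$ to the sum in $\|\nabla v\|_\beta$ and to the integral over $B_{\rho'}$.

\textbf{(c) The sources $g$, $\nu$ and $\tilde q=q-q_{\le N}$ on $B_\rho$.} The measure
\[
d\mathfrak m=|y|^{-n}\big((|g|+|y||\nu|)\,dy'+|\tilde q|\,dy\big)
\]
satisfies $\rho^N\int_{B_\rho}|y|^{-N-\beta'}d\mathfrak m\le\Xi$. Since these sources are $O(|y|^{N+1})$, the Taylor terms of degree at most $N$ of their contribution $f$ are obtained by integrating $\mathcal K_j$. By \eqref{ker} they satisfy \eqref{tay}.

Let $\eta_x=|x|^{4N}$. Suppose that $x\in B_{\rho'}$ and $|x_n|>\eta_x$. The sources in $B_{\eta_x}(x)$ then contribute at most $C(|\tilde q(x)|+\eta_x^{1/3}[\tilde q]_{C^{1/3}})$ to $f(x)$, by the usual singular integral estimate. Since $[\tilde q]_{C^{1/3}}\le CN\rho^{-1}\Xi$, the weighted integral of this term is at most $CN\Xi$.

For the remaining sources we use
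\[
\int_{B_{\rho'}}\big|\mathcal K\chi_{\{|x-y|>\eta_x\}}-\mathcal K_{\le N}\big|\,|x|^{-N-\beta-n}dx\le Ce^{4\ell N}|y|^{-N-\beta-n}\log(2/|y|).
\]
For $|x|\le e^{-2\ell}|y|$ this follows by summing the tail in \eqref{ker}. For $|x|>e^{-2\ell}|y|$ we bound the two terms separately. There $|\mathcal K_{\le N}|\le CN|y|^{-n}(e^{2\ell}|x|/|y|)^N$, while $|\mathcal K|\le C|x-y|^{-n}$ for $|x|\le2|y|$ and $|\mathcal K|\le C|y|^{-n}$ otherwise. The truncation produces a factor $CN\log(2/|y|)$. Since $\beta<\beta'$, the logarithm is absorbed, and integration against the sources gives at most $Ce^{4\ell N}\Xi$.

Two regions remain. On $B_{\rho'}\cap\{|x_n|\le\eta_x\}$ the weight $|x|^{-N-\beta-n}$ has bounded integral. There we bound $\nabla v$ by \eqref{Sch} and its Taylor polynomial by \eqref{tay}. On $B_1\setminus B_{\rho'}$ we use $|\nabla v-\nabla v(0)|\le C\Theta|x|^{1/3}$ and \eqref{tay}. Each region contributes at most $Ce^{5\ell N}\Xi$. \qed

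\section{Proof of Lemma \ref{L:moment}}\label{A:moment}

\textbf{Step 1: Expansion of the kernels.} Put $z=x-y$. Expand $U$, $\Gamma_{ij}$ and $A(y+z)$ in powers of $z$, and expand $\Gamma^{1-n/2}$ by the binomial series about $|z|^{2-n}$. The kernels that give $(A\nabla v)_n$ in terms of $\nu$ and $g$ then equal those for $A=I$ plus series of terms
\[
\mathsf k(z)=P(z)|z|^{-\lambda}.
\]
Here $\lambda$ is odd, and $P$ is a homogeneous polynomial whose coefficients depend on $y\in B_1'$.

Let $d$ be the degree of homogeneity of $\mathsf k$, and let $S=\deg P+|d|+n$. Let $|P|$ be the sum of the absolute values of the coefficients of $P$. Each additional power of $z$ costs a factor $C/R$, and each order in the binomial series costs a factor $C\epsilon$. So for any prescribed $C_1$,
\begin{equation}\label{ser}
\sum C_1^S|P|\le C\epsilon,
\end{equation}
if $R$ is large and $\epsilon$ is small. We fix $R$ so that this holds for the dimensional constant $C_1$ that appears below.

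We have $d\ge-m$ in the kernel of $\nu$ and $d\ge-m-1$ in the kernel of $g$. Terms of degree $-m$ are odd, because $m$ is even. Terms of degree $-m-1$ can be grouped as derivatives $\partial_j\mathsf k_1$ of odd terms of degree $-m$.

As $t\downarrow0$, $\mathsf k(\cdot,t)$ converges to a homogeneous distribution $\mathsf k^+$ on $\Sigma$. The convergence is bounded on $C^2$ test functions, with norm at most $C^S|P|$. For $d>-m$ this is dominated convergence. For $d=-m$, subtract from the test function its value at $0$. The remaining integral $\int_{|z'|<1/t}\mathsf k(z',1)\,dz'$ converges by oddness. For $\mathsf k=\partial_j\mathsf k_1$, subtract the affine Taylor polynomial. Its linear part is covered by the previous case. Its constant part gives a boundary integral if $j<n$, and gives $-t^{-1}\int_{|z'|=1}\mathsf k_1(z',t)$ if $j=n$. The latter converges by oddness.

We may therefore apply $\Lambda$ at height $t$, use Fubini's theorem, and let $t\downarrow0$. This gives the stated formula, in which $\Phi_0$ and $\Phi_1$ are sums of terms $\Lambda(\mathsf k^+(\cdot-y))$.

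\textbf{Step 2: One term.} Freeze the coefficients of $P$. Write $N=2l-1$ and $\sigma_t=m-\frac34+2t$, so that $\sigma=\sigma_l$. Let $\mathcal R_t$ be the homogeneous distribution on $\Sigma$ that equals $|x|^{-\sigma_t}$ away from $0$. Then
\[
\Lambda=\chi\mathcal R_l,\qquad\Delta\mathcal R_t=\sigma_t(2t+\tfrac54)\,\mathcal R_{t+1}.
\]
Put $\Psi_t(y)=\langle\chi\mathcal R_t,\mathsf k^+(\cdot-y)\rangle$ and $e=d+m\ge-1$. Euler's identity gives
\[
(y\cdot\nabla-e+\sigma_t)\Psi_t=\langle(x\cdot\nabla\chi)\mathcal R_t,\ \mathsf k^+(\cdot-y)\rangle .
\]
The right side is holomorphic in a fixed ball and bounded there by $C^{S+t}|P|$. Since $\sigma_t-e$ is at distance $1/4$ from the integers, this equation has a power series solution with a bound of the same form. Thus, for $0<|y|\le c_1$,
\[
\Psi_t=H_t+W_t,
\]
where $H_t$ is homogeneous of degree $e-\sigma_t$, and $W_t$ is analytic with $|W_t|\le C^{S+t}|P|$.

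This decomposition is unique. The function $\Delta\Psi_t-\sigma_t(2t+\frac54)\Psi_{t+1}$ is analytic near $0$. Hence
\[
\Delta H_t=\sigma_t(2t+\tfrac54)H_{t+1}.
\]

The map $\mathsf k\mapsto H_0$ is linear and commutes with rotations of $\Sigma$. It follows that $H_0=|y|^{e-\sigma_0}\sum_{i\le\deg P}Y_i$, where $Y_i$ is a spherical harmonic of degree $i$. Evaluating $\Psi_0$ on $|y|=c_1$ gives $|Y_i|\le C^S|P|$. Using
\[
\Delta(|y|^{-s}Y_i)=(s+i)(s+2-m-i)|y|^{-s-2}Y_i,
\]
we obtain
\begin{equation}\label{prod}
H_l=|y|^{e-\sigma}\sum_iY_i\prod_{t<l}\Big(1+\frac{i-e}{\sigma_t}\Big)\Big(1-\frac{i+e}{2t+5/4}\Big).
\end{equation}
For $t\le S$, the $t$-th factor is at most $(1+S/(t+1))^2$ in absolute value. The product of these bounds is at most $C^S$. For $t>S$, the factor is positive and its logarithm is at most $-e/t+CS/t^2$. Therefore
\[
|H_l|\le C_1^S|P|\,l^{\max\{0,-e\}}|y|^{e-\sigma}.
\]
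By \eqref{ser}, the whole series contributes at most $C\epsilon|y|^{-\sigma}+C^N$ to $\Phi_0$, and at most $C\epsilon\,l\,|y|^{-\sigma-1}+C^N$ to $\Phi_1$.

\textbf{Step 3: The leading term.} For $A=I$ we have $\partial_nv_+=\frac12\nu-\frac12(-\Delta')^{1/2}g$. The first term contributes $\frac12|y|^{-\sigma}$ to $\Phi_0$. For the second we use the classical formula, in which $\Gamma$ is Euler's function:
\[
(-\Delta')^{1/2}|y|^{-s}=2\,\frac{\Gamma(\frac{s+1}2)\,\Gamma(\frac{m-s}2)}{\Gamma(\frac s2)\,\Gamma(\frac{m-s-1}2)}\,|y|^{-s-1}.
\]
At $s=\sigma_0$ the constant is negative, because $\Gamma(-1/8)<0$. So $H_0=c|y|^{-\sigma_0-1}$ with $c>0$. Formula \eqref{prod} with $i=0$ and $e=-1$ gives $H_l\ge c'\,l\,|y|^{-\sigma-1}$. For small $\epsilon$, this dominates the error from Step 2. \qed

\end{document}
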